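\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{subsection}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\DR}{{\rm DR}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Flat Resolutions and Period Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

\subsection{}
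On a projective manifold, every coherent sheaf is a quotient of a vector
bundle. There is also a bundle of affine spaces whose total space is an affine
variety, a \emph{Jouanolou device} \cite{Jo}. We study what remains of these
two facts when the bundles are required to be flat.

On a simply connected manifold of positive dimension both fail. They also
fail on an abelian variety. There the universal vector extension is a flat
affine bundle whose total space is Stein, but it has no non-constant regular
function. (For an elliptic curve this is Serre's example
\cite[Ch.~VI, \S3]{HaA}.) In both cases the trouble is that all flat bundles
are semistable. So one has to find out how unstable a flat bundle can be. We
will see that its instability is always accounted for by a period map.

\subsection{}
Throughout, $X$ is a smooth connected projective variety of dimension $n\ge1$
over $\C$. A vector bundle is \emph{flat} if it carries an integrable
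algebraic connection. Maps between flat bundles are only assumed to be
$\sO_X$-linear, unless we call them horizontal. A \emph{variation} is a
polarized complex variation of Hodge structure. No lattice is given, and the
monodromy need not be discrete. The period map of a variation is defined on
the universal cover of $X$. We call it \emph{finite} if its fibres are
discrete.

The first example is a curve of genus $\ge2$ with a theta characteristic $N$.
The non-split extension
\begin{equation}\label{eqn:oper}
0\to N\to V\to N^{-1}\to0
\end{equation}
is flat (cf.\ \cite{Gu}). It has a quotient of negative degree, so every
coherent sheaf on the curve is a quotient of a sum of tensor powers of $V$.

\subsubsection{Questions}\label{questions}
For which $X$ is every coherent sheaf a quotient of a flat bundle? Which $X$
have a flat Jouanolou device?

\medskip

We have not seen these questions posed in print. We answer the first
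completely, and the second up to a finite cover.

\subsection{}
The answer to the first question is the following.

\begin{thm}\label{thm:main}
The following conditions on $X$ are equivalent.
\begin{enumerate}
\item[(a)] $X$ carries a variation with finite period map.
\item[(b)] Some flat bundle on $X$ has an ample line subbundle.
\item[(c)] Every coherent sheaf on $X$ is a quotient of a flat bundle.
\item[(d)] The flat bundles generate the bounded derived category $D^b(X)$ of
coherent sheaves under shifts, cones and direct summands.
\item[(e)] There is a flat principal bundle on $X$, under a linear algebraic
group, whose total space is quasi-affine.
\end{enumerate}
\end{thm}

That (a) implies (b) is a consequence of Griffiths' curvature formula
\cite{Gr}. The new point is the converse: each of the algebraic conditions
(b)--(e) produces a finite period map. The closest earlier result known to us
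is Simpson's theorem that every flat bundle deforms to a variation
\cite{SiH}. We use it in the filtered form of \cite{SiI}, \cite{La} and
\cite{LSZ} to attach to a flat bundle $V$ a variation, with Griffiths line
bundle $\lambda$, such that
\begin{equation}\label{eqn:key}
\deg S\le\deg f^*\lambda
\end{equation}
for every curve $f:C\to X$ and every subsheaf $S\subset f^*V$. The bound does
not involve the genus of $C$. Up to a constant it passes to every complex
built from $V$, and if an ample line bundle is such a complex, it forces
$\lambda$ to be ample. The proof is given in sections \ref{sec:unstable} and
\ref{sec:proof}.

\subsection{}
For the second question we prove in section \ref{sec:covers}

\begin{thm}\label{thm:device}
There exist a smooth connected projective variety $X'$, a finite surjective
morphism $X'\to X$, and a flat $\A^{2n}$-bundle over $X'$ whose total space is
an affine variety.
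\end{thm}

It follows that on $X'$ every class of positive degree in the cohomology of a
coherent sheaf is the image of a class in the cohomology of a local system
(proposition \ref{prop:coh}).

\subsection{}
Examples are discussed in section \ref{sec:ex}. A flat Jouanolou device
implies the conditions of theorem \ref{thm:main}, but not conversely.
Irreducible compact locally symmetric varieties of higher rank satisfy these
conditions and have no such device, whereas certain ball quotients have one.
We have no criterion for the existence of a flat device on $X$ itself, and in
this respect our answer to the second question is incomplete.

\section{Flat Affine Bundles}\label{sec:affine}

\subsection{}
Let $B$ be a vector bundle on $X$. A class $e\in H^1(X,B)$ corresponds to an
extension
\begin{equation}\label{eqn:ext}
0\to\sO_X\to A\to B^*\to0
\end{equation}
and to a $B$-torsor $\pi:Y\to X$. With projective bundles of quotients,
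$$Y=\P(A)-\P(B^*),\qquad \sA:=\pi_*\sO_Y=\varinjlim_k\Sym^kA .$$
The divisor $\P(B^*)$ is the zero locus of the section $1$ of
$\sO_{\P(A)}(1)$.

We say that $Y$ is \emph{flat} if \eqref{eqn:ext} is a sequence of bundles
with integrable connections and horizontal maps, the connection on $\sO_X$
being $d$. For a given connection on $B$, such sequences are classified by
$$H^1_{\DR}(X,B)=H^1(\pi_1(X,x),B_x),$$
and $e$ is obtained by applying the natural map $H^1_{\DR}(X,B)\to H^1(X,B)$.

\begin{lem}\label{lem:push}
Let $\varphi:B\to F$ be a map of vector bundles, and let $e\in H^1(X,B)$. If
the torsor of $\varphi_*e$ is an affine variety, so is the torsor of $e$.
\end{lem}
\begin{proof}
There is an $X$-morphism from the second torsor to the first. Both are affine
over $X$, so this morphism is affine.
\end{proof}

\subsection{}
If $W$ is a bundle with integrable connection and $\varphi:W\to\sF$ is a map
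to a coherent sheaf, we also write $\varphi_*$ for the composition
$$H^q_{\DR}(X,W)\to H^q(X,W)\to H^q(X,\sF).$$

\begin{prop}\label{prop:coh}
$X$ has a flat Jouanolou device if and only if, for every coherent sheaf $\sF$
and every $q\ge1$, each class in $H^q(X,\sF)$ is of the form $\varphi_*c$ for
some $W$, $\varphi$ as above and some $c\in H^q_{\DR}(X,W)$.
\end{prop}
\begin{proof}
By \cite[Lemme 1.5]{Jo} there are a vector bundle $F$ and a class in
$H^1(X,F)$ whose torsor is affine. If this class is $\varphi_*c$, the flat
affine bundle defined by $c$ is affine by lemma \ref{lem:push}.

Conversely, let $Y$ be a flat device. The relative forms on $Y/X$ of total
degree $\le k$ in the fibre coordinates and their differentials form a complex
$$K_k^\bullet:\quad\Sym^kA\to\Sym^{k-1}A\otimes B^*\to
\Sym^{k-2}A\otimes\wedge^2B^*\to\cdots$$
By the polynomial Poincar\'e lemma it is a resolution of $\sO_X$. Its
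differentials commute with affine transformations of the fibre, so they are
horizontal. Let $Z_k\subset K_k^q$ be the flat subbundle of closed forms. We
have a locally split exact sequence of horizontal maps
\begin{equation}\label{eqn:res}
0\to\sO_X\to K_k^0\to\cdots\to K_k^{q-1}\to Z_k\to0 .
\end{equation}
Tensor it with $W=Z_k^*$, and let $c\in H^q_{\DR}(X,W)$ be the image of
${\rm id}\in H^0_{\DR}(X,W\otimes Z_k)$ under the iterated boundary map. By
naturality, the iterated boundary map
\begin{equation}\label{eqn:bdry}
\Hom(W,\sF)=H^0(X,\sF\otimes Z_k)\to H^q(X,\sF)
\end{equation}
of the sequence \eqref{eqn:res} tensored with $\sF$ is
$\varphi\mapsto\varphi_*c$. Since $Y$ is affine, we have for $i>0$
$$\varinjlim_kH^i(X,\sF\otimes K_k^j)=
H^i\bigl(Y,\pi^*(\sF\otimes\wedge^jB^*)\bigr)=0 .$$
Hence \eqref{eqn:bdry} is surjective in the limit over $k$.
\end{proof}

\begin{cor}
Assume $X$ has a flat Jouanolou device, and let $V$ be a bundle with
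integrable connection. For each class in $H^i_{\DR}(X,V)$ there is a
horizontal embedding $V\subset V'$ such that the image of the class is
represented by a global closed $i$-form with values in $V'$.
\end{cor}
\begin{proof}
The sheaves $V\otimes\sA\otimes\Omega^p_X$ have no higher cohomology, so
$H^i_{\DR}(X,V\otimes\sA)$ is computed by global forms. Cohomology commutes
with the direct limit defining $\sA$, so we may take $V'=V\otimes\Sym^kA$ with
$k$ large.
\end{proof}

\section{Curves and Finite Covers}\label{sec:covers}

\subsection{}
We begin with dimension one.

\begin{prop}\label{prop:curve}
A smooth projective curve $C$ of genus $g\ge2$ has a flat Jouanolou device
with fibre $\A^2$.
\end{prop}
\begin{proof}
Choose $N$ with $N^2\cong\Omega^1_C$, and let $V$ be the extension
\eqref{eqn:oper} given by a non-zero class in $H^1(C,\Omega^1_C)$. It is
indecomposable. Indeed, suppose $V=M\oplus M^{-1}$ with $\deg M\ge0$. Then
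$N\to M^{-1}$ is zero, so $N=M$ and the sequence splits. As $\deg V=0$, Weil's
theorem \cite[Theorem 10]{At} gives a connection $\nabla$ on $V$. It does not
preserve $N$, because $\deg N\ne0$. So the linear map
\begin{equation}\label{eqn:sff}
N\to N^{-1}\otimes\Omega^1_C\cong N
\end{equation}
induced by $\nabla$ is an isomorphism.

The de Rham complex of $V$ maps onto $N^{-1}$, placed in degree $0$, with
kernel $[N\to V\otimes\Omega^1_C]$. By \eqref{eqn:sff} this kernel is
quasi-isomorphic to its subcomplex $N\otimes\Omega^1_C[-1]$. We get an exact
sequence
$$H^1_{\DR}(C,V)\to H^1(C,N^{-1})\to H^1(C,N\otimes\Omega^1_C)=0 .$$
The middle group has dimension $2g-2$. Choose $c\in H^1_{\DR}(C,V)$ with
non-zero image $e$ in it. By lemma \ref{lem:push} it suffices to show that the
torsor of $e$ is affine.

Let $0\to\sO_C\to A\to N\to0$ be the non-split extension defined by $e$, and
let $M$ be a line bundle quotient of $A$. If $\sO_C\to M$ is zero, then $M=N$.
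Otherwise $\deg M\ge0$, and equality would split the extension. Thus $A$ and
all its quotient line bundles have positive degree, and $A$ is ample by
\cite[Theorem 2.4]{HaC}. The torsor of $e$ is therefore the complement of an
ample divisor in $\P(A)$.
\end{proof}

\subsection{}
Flat devices are preserved by the following operations.

\begin{lem}\label{lem:ops}
\begin{enumerate}
\item[(i)] A product of varieties with flat Jouanolou devices has one.
\item[(ii)] If $X'\to X$ is a finite morphism and $X$ has a flat Jouanolou
device, so does $X'$.
\item[(iii)] If $X'\to X$ is a finite \'etale cover and $X'$ has a flat
Jouanolou device, so does $X$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i) take the product of the devices. For (ii) take the pullback, which is
finite over an affine variety. In (iii) we may assume, by (ii), that the cover
is Galois with group $G$. Let $Y'$ be a flat device on $X'$. The fibre product
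over $X'$ of the $g^*Y'$, $g\in G$, is a $G$-equivariant flat affine bundle.
It is closed in a product of affine varieties, hence affine. Its quotient by
$G$ is a flat device on $X$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:device}]
Choose a finite morphism $X\to\P^n$. Let $C$ be a curve of genus $2$. A
non-constant map $C\to\P^1$ gives a finite morphism
$$h:C^n\to(\P^1)^n\to\Sym^n\P^1=\P^n .$$
After composing $h$ with a general automorphism of $\P^n$, the fibre product
$X\times_{\P^n}C^n$ is smooth of pure dimension $n$ by \cite[Theorem 2]{Kl}.
Let $X'$ be a connected component. It is finite over $X$, and it maps onto $X$
for reasons of dimension. It is also finite over $C^n$. Now apply proposition
\ref{prop:curve} and lemma \ref{lem:ops} (i), (ii).
\end{proof}

\section{The Griffiths Bundle}\label{sec:griffiths}

\subsection{}
We recall some formulas from \cite{Gr} and \cite{SiH}. Let $H$ be a variation
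on $X$, with Hodge filtration numbered so that $H=F^0\supset F^1\supset\cdots$.
Put $E^p=F^p/F^{p+1}$ and $E=\bigoplus E^p$. The connection induces the Higgs
field $\theta:E^p\to E^{p-1}\otimes\Omega^1_X$, which is the differential of
the period map $\Phi$. The \emph{Griffiths bundle} is
\begin{equation}\label{eqn:lambda}
\lambda=\bigotimes_{p\ge1}\det F^p=\bigotimes_p(\det E^p)^{\otimes p}.
\end{equation}
It is a line subbundle of the flat bundle
$\bigotimes_{p\ge1}\wedge^{{\rm rk}\,F^p}H$. The Griffiths bundle of a direct
sum of variations is the tensor product of their Griffiths bundles.

The Hodge metric on $E$ has curvature $\Theta=-[\theta,\theta^*]$. On a curve
with local coordinate $z$, write $\theta=T\,dz$. Then
\begin{equation}\label{eqn:curv}
\Theta=(T^*T-TT^*)\,dz\wedge d\bar z .
\end{equation}
Let $t_p$ be the trace of $T^*T$ on $E^p$. The trace of $T^*T-TT^*$ on $E^p$
is $t_p-t_{p+1}$, and $\sum_pp\,(t_p-t_{p+1})=\sum_pt_p$. So the Chern form of
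$\lambda$ is
\begin{equation}\label{eqn:omega}
\omega=\frac{i}{2\pi}\Tr(\theta\wedge\theta^*).
\end{equation}
It is semipositive, and its kernel at each point is the kernel of $d\Phi$.

\subsection{}
The next lemma is standard. We include the proof because the monodromy is not
assumed to be discrete.

\begin{lem}\label{lem:ample}
The period map is finite if and only if $\lambda$ is ample.
\end{lem}
\begin{proof}
Let $Z\subset X$ be a closed irreducible subvariety of dimension $m>0$. The
number $\lambda^m\cdot Z=\int_Z\omega^m$ is positive if and only if $\Phi|Z$
is an immersion at some smooth point of $Z$. If $\Phi$ has discrete fibres,
this holds for every $Z$ by the constant rank theorem, and $\lambda$ is ample
by the Nakai-Moishezon criterion.

Suppose that some fibre is not discrete. By Remmert's semicontinuity theorem,
the points which are not isolated in their fibre form a closed analytic subset
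of the universal cover. It is invariant under the fundamental group, so it is
the preimage of a non-empty algebraic subset $\Sigma\subset X$. Let $Z$ be an
irreducible component of $\Sigma$, and let $x\in Z$ be a smooth point of
$\Sigma$. A branch of positive dimension of the fibre through $x$ lies in
$\Sigma$, and therefore, near $x$, in $Z$. So $m=\dim Z>0$, and $\Phi|Z$ is
not an immersion at any such $x$. Hence $\lambda^m\cdot Z=0$, and $\lambda$ is
not ample.
\end{proof}

\section{Instability of Flat Bundles}\label{sec:unstable}

\subsection{}
By a \emph{curve in $X$} we mean a morphism $f:C\to X$ from a smooth connected
projective curve. For a coherent sheaf $M$ on $C$ put
$$d^+(M)=\max_{S\subset M}\deg S,\qquad
d^-(M)=\max_{S\subset M}\bigl(-\deg(M/S)\bigr).$$
Here $S$ runs through the coherent subsheaves, and the degree of a torsion
sheaf is its length. Both numbers are finite and non-negative, and
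$d^+(M)-d^-(M)=\deg M$. For an exact sequence $0\to M'\to M\to M''\to0$ we have
\begin{gather}
d^\pm(M)\le d^\pm(M')+d^\pm(M''),\label{eqn:d1}\\
d^+(M')\le d^+(M),\qquad d^-(M'')\le d^-(M),\label{eqn:d2}\\
d^+(M'')\le d^+(M)+d^-(M'),\qquad d^-(M')\le d^-(M)+d^+(M'').\label{eqn:d3}
\end{gather}
The first two lines are clear. For the third, a subsheaf $S\subset M''$ has
preimage of degree $\deg S+\deg M'\le d^+(M)$, and $-\deg M'\le d^-(M')$.
Dually, for $S\subset M'$ we have
$-\deg(M'/S)=-\deg(M/S)+\deg M''\le d^-(M)+d^+(M'')$.

\subsection{}
We now prove \eqref{eqn:key}. Fix an ample line bundle on $X$. We need the
following results.
\begin{enumerate}
\item[(S1)] A slope semistable bundle with integrable connection has a
Griffiths transverse filtration whose graded Higgs sheaf is torsion free and
slope semistable. This is due to Simpson \cite{SiI} for curves, and is
\cite[Theorem 5.5]{La} or \cite[Theorem A.4]{LSZ} in general.
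\item[(S2)] Let a torsion free semistable Higgs sheaf have vanishing rational
Chern classes, and so the Hilbert polynomial of a trivial bundle. Then it is
locally free, and it is a successive extension of stable Higgs bundles with
vanishing rational Chern classes \cite[Theorem 2]{SiH}.
\item[(S3)] Let $(E,\theta)$ be a stable Higgs bundle with vanishing rational
Chern classes. If $(E,\theta)\cong(E,t\theta)$ for some $t\in\C^*$ which is
not a root of unity, then $(E,\theta)$ is the graded Higgs bundle of a
variation \cite[Lemma 4.1, Corollary 4.2]{SiH}.
\end{enumerate}

\begin{thm}\label{thm:bound}
Let $V$ be a flat bundle on $X$. There is a variation on $X$, with Griffiths
bundle $\lambda$, such that
$$d^+(f^*V)=d^-(f^*V)\le\deg f^*\lambda$$
for every curve $f:C\to X$.
\end{thm}
\begin{proof}
Choose an integrable connection on $V$. Every subsheaf which it preserves has
degree $0$, so (S1) applies. Let $(G,\theta)$ be the resulting graded Higgs
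sheaf. It has the same class in $K_0(X)$ as $V$, so its rational Chern classes
vanish. By (S2) it is locally free. In particular the filtration of $V$ is by
subbundles.

Again by (S2), $(G,\theta)$ is a successive extension of stable Higgs bundles
$(E_j,\theta_j)$, $1\le j\le m$, with vanishing rational Chern classes. The
grading gives an isomorphism $(G,\theta)\cong(G,2\theta)$. By the
Jordan-H\"older theorem, doubling the Higgs field permutes the isomorphism
classes of the $(E_j,\theta_j)$. Thus
$(E_j,\theta_j)\cong(E_j,2^{m!}\theta_j)$, and by (S3) each $(E_j,\theta_j)$
comes from a variation $H_j$. Let $\lambda_j$ be its Griffiths bundle.

Let $S\subset f^*E_j$ be a subbundle, and let $P$ be the orthogonal projection
onto it. Curvature decreases in subbundles. With the notation of
\eqref{eqn:curv} we have
$$\Tr\bigl(P(T^*T-TT^*)\bigr)\le\Tr(PT^*T)\le\Tr(T^*T).$$
Integrating over $C$ and using \eqref{eqn:omega}, we find
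$\deg S\le\deg f^*\lambda_j$. Saturating a subsheaf does not lower its degree,
so $d^+(f^*E_j)\le\deg f^*\lambda_j$.

All our filtrations are by subbundles, so they pull back to $C$. The function
$d^+$ is additive on direct sums. Applying \eqref{eqn:d1} first to the
filtration of $V$ and then to that of $G$, we get
$$d^+(f^*V)\le d^+(f^*G)\le\sum_jd^+(f^*E_j)\le\sum_j\deg f^*\lambda_j .$$
So we may take the variation $\bigoplus H_j$. Finally $d^+(f^*V)=d^-(f^*V)$,
since $f^*V$ has degree $0$.
\end{proof}

\subsection{}
To pass to complexes, define for $M\in D^b(C)$
$$\|M\|=\sum_i\bigl(d^+(\sH^iM)+d^-(\sH^iM)\bigr).$$
This is a degenerate form of the mass of an object with respect to a stability
condition, and the following lemma is a weak form of the triangle inequality
for mass \cite{Ik}.

\begin{lem}\label{lem:mass}
If $M'\to M\to M''\to M'[1]$ is a distinguished triangle in $D^b(C)$, then
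$\|M\|\le2\|M'\|+2\|M''\|$.
\end{lem}
\begin{proof}
Let $M_{-2}\to M_{-1}\to M_0\to M_1\to M_2$ be an exact sequence of coherent
sheaves, and let $I_j\subset M_j$ be the image of $M_{j-1}$. From
\eqref{eqn:d1}--\eqref{eqn:d3} we get
\begin{align*}
d^+(M_0)&\le d^+(I_0)+d^+(I_1)\le d^+(M_{-1})+d^-(M_{-2})+d^+(M_1),\\
d^-(M_0)&\le d^-(I_0)+d^-(I_1)\le d^-(M_{-1})+d^-(M_1)+d^+(M_2).
\end{align*}
Apply this to the long exact sequence of the triangle with $M_0=\sH^iM$, and
sum over $i$.
\end{proof}

\begin{prop}\label{prop:thick}
Let $V$ and $\lambda$ be as in theorem \ref{thm:bound}. Suppose $M\in D^b(X)$
is obtained from $V$ by finitely many shifts, cones and passages to a direct
summand. Then there is an integer $c>0$ such that
$$\|Lf^*M\|\le c\,\deg f^*\lambda$$
for every curve $f:C\to X$.
\end{prop}
\begin{proof}
For $M=V$ we may take $c=2$. The quantity $\|Lf^*M\|$ is unchanged by a shift,
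and does not increase when $M$ is replaced by a direct summand. Cones are
handled by lemma \ref{lem:mass}.
\end{proof}

\section{Flat Resolutions and Period Maps}\label{sec:proof}

\subsection{}
We turn to the proof of theorem \ref{thm:main}. We will show
$${\rm(a)}\Rightarrow{\rm(b)}\Rightarrow{\rm(e)}\Rightarrow{\rm(c)}
\Rightarrow{\rm(d)}\Rightarrow{\rm(a)}.$$

\begin{proof}[Proof of theorem \ref{thm:main}]
(a) $\Rightarrow$ (b). The Griffiths bundle is a line subbundle of a flat
bundle, and it is ample by lemma \ref{lem:ample}.

(b) $\Rightarrow$ (e). Let $L\subset V$ be an ample line subbundle of a flat
bundle of rank $r$, and let $\pi:P\to X$ be the frame bundle of $V$. The
components of $\pi^*L\subset\pi^*V=\sO_P^r$ are sections $u_1,\ldots,u_r$ of
$\pi^*L^{-1}$ with no common zero. Choose $m>0$ and sections $s_j$ of $L^m$
such that the sets $\{s_j\ne0\}$ are affine and cover $X$. Then
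$h_{ij}=u_i^m\cdot\pi^*s_j$ is a regular function on $P$, and the sets
$\{h_{ij}\ne0\}$ cover $P$. Each of them is the complement of the zero locus
of a section of a line bundle in the affine variety $\pi^{-1}\{s_j\ne0\}$, and
so is affine. Thus $\sO_P$ is ample, which means that $P$ is quasi-affine.

(e) $\Rightarrow$ (c). Let $\pi:P\to X$ be a flat principal $G$-bundle with
$P$ quasi-affine, and let $\sF$ be coherent on $X$. Then $\pi^*\sF$ is
generated by its global sections. As $\pi^*\sF$ is $G$-linearized,
$H^0(P,\pi^*\sF)$ is a union of finite dimensional algebraic representations
of $G$. One of them, say $W$, already generates $\pi^*\sF$. The equivariant
surjection $W\otimes\sO_P\to\pi^*\sF$ descends to a surjection from the flat
bundle $P\times^GW$ onto $\sF$.

(c) $\Rightarrow$ (d). A coherent sheaf $\sF$ fits into an exact sequence
$$0\to\sG\to V_n\to\cdots\to V_0\to\sF\to0$$
with the $V_i$ flat. This gives a distinguished triangle
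$\sG[n]\to V_\bullet\to\sF\to\sG[n+1]$. The last arrow vanishes, because
$\Ext^{n+1}(\sF,\sG)=0$ on a smooth projective variety of dimension $n$. So
$\sF$ is a direct summand of $V_\bullet$. Coherent sheaves generate $D^b(X)$.

(d) $\Rightarrow$ (a). Let $L$ be an ample line bundle. It is obtained from
finitely many flat bundles, and hence from their direct sum $V$, by shifts,
cones and direct summands. Let $\lambda$ be attached to $V$ by theorem
\ref{thm:bound}. By proposition \ref{prop:thick} there is a $c>0$ with
$$\deg f^*L=\|f^*L\|\le c\,\deg f^*\lambda$$
for all curves $f$ in $X$. So $\lambda^c\otimes L^{-1}$ is nef. It follows
that $\lambda$ is ample, and the period map is finite by lemma
\ref{lem:ample}.
\end{proof}

\subsection{}
When these conditions fail, theorem \ref{thm:bound} still expresses the size
of the period maps on $X$ in terms of flat bundles.

\begin{cor}
\begin{enumerate}
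\item[(i)] The largest generic rank of a period map on $X$ equals the largest
numerical dimension of a nef line subbundle of a flat bundle on $X$.
\item[(ii)] Let $f:C\to X$ be a curve. Every period map on $X$ is constant
along $f$ if and only if $f^*V$ is semistable for every flat bundle $V$ on $X$.
\end{enumerate}
\end{cor}
\begin{proof}
By \eqref{eqn:omega}, a Griffiths bundle is nef and its numerical dimension is
the generic rank of the period map. It is a subbundle of a flat bundle.
Conversely, let $L$ be a nef line subbundle of a flat bundle $V$, and let
$\lambda$ be as in theorem \ref{thm:bound}. Then $\lambda\otimes L^{-1}$ is
nef, so $\lambda^m\cdot D^{n-m}\ge L^m\cdot D^{n-m}$ for $D$ ample and
$0\le m\le n$. This proves (i).

If all period maps are constant along $f$, then $\deg f^*\lambda=0$ for every
Griffiths bundle, and theorem \ref{thm:bound} gives $d^+(f^*V)=0$. If one of
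them is not constant, $f^*\lambda$ has positive degree and destabilizes the
pullback of a flat bundle containing $\lambda$. This proves (ii).
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{}\label{ex:implies}
Suppose $X$ has a flat Jouanolou device $Y$, a torsor under $B$. The bundle of
affine frames of $Y$ is a flat principal bundle under the affine group. It is
the frame bundle of the pullback of $B$ to $Y$, so it is an affine variety. By
theorem \ref{thm:main}, $X$ carries a variation with finite period map.

\subsection{}
If $\pi_1(X)$ is abelian, every flat bundle is a successive extension of flat
line bundles. It is then semistable on every curve, and condition (b) fails.
Together with proposition \ref{prop:curve} and \ref{ex:implies}, this shows
that a curve has a flat Jouanolou device if and only if its genus is at least
$2$. It also shows that the cover in theorem \ref{thm:device} cannot in
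general be taken \'etale.

The fibre $\A^2$ in proposition \ref{prop:curve} is as small as possible. A
flat $\A^1$-bundle over a curve is the complement, in a ruled surface, of a
section of self-intersection $0$. It is not affine, because the complement of
an affine open set in a smooth projective surface supports an ample divisor
\cite[Ch.~II, Theorem 4.2]{HaA}.

\subsection{}
Let $X=\Gamma\backslash\mathcal D$, where $\mathcal D$ is a bounded symmetric
domain of rank $\ge2$ and $\Gamma$ is a torsion free, irreducible, cocompact
lattice in ${\rm Aut}^0(\mathcal D)$. The adjoint representation defines a
variation whose period map is an immersion, so the conditions of theorem
\ref{thm:main} hold. On the other hand, $H^1(\Gamma,W)=0$ for every finite
dimensional complex representation $W$ of $\Gamma$, by a theorem of Margulis
\cite[Ch.~IX, Theorem 6.15]{Ma}. So every flat affine bundle on $X$ has a
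section. Its total space contains a copy of $X$, and is not affine.

\subsection{}
In rank one the situation is different. Let $X=\Gamma\backslash\B^n$, with
$\Gamma\subset{\rm PU}(n,1)$ a torsion free, cocompact arithmetic lattice.
Suppose there is a non-constant map from $X$ to a curve $C$ of genus $\ge2$.
We claim that $X$ has a flat Jouanolou device.

Write $f:\B^n\to C$ for the corresponding $\Gamma$-invariant map. The group
${\rm PU}(n,1)$ is transitive on the complex tangent lines of $\B^n$, and the
commensurator $\Lambda$ of $\Gamma$ is dense in it. So for each tangent line
$\ell$ there is a $g\in\Lambda$ with $d(f\circ g)|\ell\ne0$. By compactness, a
finite set $S\subset\Lambda$ suffices for all $\ell$ over a compact
fundamental set for $\Gamma$. Then the maps $f\circ g$ with
$g\in\Gamma S\Gamma$ suffice for all $\ell$. There are only finitely many of
these maps, say $m$, and $\Gamma$ permutes them. Let $\Gamma'$ be the kernel
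of this permutation action. We obtain a morphism
$\Gamma'\backslash\B^n\to C^m$ which is unramified, and therefore finite. The
claim follows from proposition \ref{prop:curve} and lemma \ref{lem:ops}.

\end{document}
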